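# Singular quantum limits of cat maps, and when a Lebesgue component is forced

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faure and Nonnenmacher asked whether a singular continuous measure can be a semiclassical measure of a quantum cat map on $\mathbb T^2$. We show that it can: every Gibbs measure with a $C^2$-small potential is one. We also determine all semiclassical measures along a family of short-period sequences. In higher dimensions the typical behaviour is the opposite. If every power of the matrix has irreducible characteristic polynomial, and the Lyapunov exponents do not all have the same absolute value, then every semiclassical measure has a Lebesgue component of weight at least $1/2$.

## 1. Introduction

### Setting

Write $e(x)=e^{2\pi ix}$, $e_m(x)=e(m\cdot x)$ and $\hat\mu(m)=\int e_m\,d\mu$. Let $\omega(m,n)=m\cdot Jn$ be the standard symplectic form. Inner products are linear in the second variable.

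Let $A\in \mathrm{Sp}(2d,\mathbb Z)$ act on $\mathbb T^{2d}$. Let $\Lambda$ be its spectral radius and put $B=A^{\mathsf T}$. The quantum cat map is a unitary operator $U_N$ on a space $\mathcal H_N$ of dimension $N^d$. The Weyl quantizations $T_N(m)$ of the characters $e_m$ are unitary and satisfy
$$T_N(m)T_N(n)=e\Big(\frac{\omega(m,n)}{2N}\Big)T_N(m+n),\qquad U_N^{-1}T_N(m)U_N=T_N(Bm).\tag{1}$$
A probability measure $\mu$ is a *semiclassical measure along* $N_j\to\infty$ if there are unit eigenvectors $\psi_j$ of $U_{N_j}$ with $\langle\psi_j,T_{N_j}(m)\psi_j\rangle\to\hat\mu(m)$ for all $m$. Such a measure is $A$-invariant.

Our lower bounds on the Lebesgue component use only (1), so they hold for any Bloch parameters. Our constructions use $d=1$, even $N$, and the standard periodic quantization
$$\mathcal H_N=\ell^2(\mathbb Z/N),\qquad T_N(m)\psi(x)=e\Big(\frac{m_1m_2}{2N}+\frac{m_2x}{N}\Big)\psi(x+m_1).$$
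These operators span $\operatorname{End}\mathcal H_N$, depend only on $m$ modulo $2N$, and have trace zero unless $m\in N\mathbb Z^2$.

### Previous results

**Dimension two ($d=1$).** Faure, Nonnenmacher and De Bièvre [FND] constructed half-scarred eigenfunctions. It follows that $\frac12(\mathrm{Leb}+\nu)$ is a semiclassical measure for every invariant probability measure $\nu$. To my knowledge, all previously known examples have this form.

Three restrictions are known:

- The atomic mass is at most the Lebesgue mass [FN].
- The entropy is at least $\frac12\log\Lambda$ [Br, Ri].
- The support is the whole torus [Sc].

Faure and Nonnenmacher posed the problem of determining the semiclassical measures. They wrote: "We do not know if a singular continuous invariant measure $\nu$ can be a semiclassical measure" [FN, §5.1]. Singular examples exist for the Walsh-quantized baker's map [AN], a different quantization with an exact tensor product structure. For Anosov geodesic flows, it is conjectured that a Liouville component is always present [Dy, §4.1].

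**Higher dimensions.** Call $A$ *totally irreducible* if every $A^k$, $k\geq1$, has irreducible characteristic polynomial over $\mathbb Q$. For such $A$, Kim [Ki] proved full support, extending Dyatlov–Jézéquel [DJ].

Rivière and Wolf [RW] obtained a Lebesgue component of weight at least $\frac12-\varepsilon$ for *joint* eigenfunctions of $U_N$ and a second, suitably chosen commuting cat map. Under related hypotheses, equidistribution is known for Hecke eigenfunctions [Ke] and along a density-one set of $N$ [KORS].

For arbitrary eigenfunctions and arbitrary $N$, Rivière [Ri] proved
$$h(\mu)\ge\sum_{\lambda\in\operatorname{spec}A}\max\big(\log|\lambda|-\tfrac12\log\Lambda,\,0\big).\tag{2}$$
The conjectured bound is $h(\mu)\ge\frac12h_{\rm top}(A)$ (see [AKN] and [Ki, §1.2]).

### New results

In Theorems A–C, $A\in \mathrm{SL}(2,\mathbb Z)$ is any hyperbolic matrix, with eigenvalues $\lambda^{\pm1}$ and $|\lambda|=\Lambda>1$.

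We use the following classical facts [Si, Bo]. For real Hölder $f$, the probability measures proportional to
$$\exp\Big(\sum_{t=-\ell}^{\ell-1}f\circ A^t\Big)\,dx$$
converge weakly to the Gibbs measure $\mu_f$. This measure is invariant, nonatomic and Bernoulli. It is singular unless $f$ is a constant plus a continuous coboundary. In particular, it is singular when $f(0)\ne\int f\,dx$.

**Theorem A.** *There is $\varepsilon=\varepsilon(A)>0$ such that $\mu_f$ is a semiclassical measure whenever $\|f\|_{C^2}\le\varepsilon$.*

Taking $f$ to be a small nonzero multiple of $\cos2\pi x_1$ answers the question of Faure and Nonnenmacher. It also disproves the cat map analogue of the Liouville component conjecture.

Theorem A will follow from a classification. Put
$$u_k=\frac{\lambda^k-\lambda^{-k}}{\lambda-\lambda^{-1}}\in\mathbb Z$$
and fix an integer $q\ge1$. Call $k>0$ *admissible* if $k$ is even and $4q\mid u_k$, and then set $N_k=|u_k|/(2q)$. There are infinitely many admissible $k$, because $(u_k)$ is purely periodic modulo $4q$ and $u_0=0$.

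For $v=(m,n)$ and $v'=(m',n')$ in $\mathbb Z^2\times\mathbb Z^2$, put
$$[v,v']=\omega(m,n')+\omega(n,m'),\qquad \sigma(v,v')=e\big(q\Lambda[v,v']\big).$$
A *state* is a function $\phi:\mathbb Z^4\to\mathbb C$ such that $\phi(0)=1$ and the kernel $\overline{\sigma(v,w)}\,\phi(w-v)$ is positive semidefinite. By Bochner's theorem, $\phi(m,0)$ and $\phi(0,m)$ are the Fourier coefficients of two probability measures on $\mathbb T^2$. We call these the *marginals* of $\phi$. Define
$$\mathcal S_q=\{\mu\text{ invariant}:\ \text{some state has both marginals equal to }\mu\}.$$

**Theorem B.**

1. *Every semiclassical measure along a subsequence of $(N_k)$ lies in $\mathcal S_q$. Every element of $\mathcal S_q$ is a semiclassical measure along the whole sequence.*
2. *The set $\mathcal S_q$ is compact and convex, and contains every invariant probability measure $\mu\ge\frac12\mathrm{Leb}$.*
3. *The ergodic singular continuous measures form a dense $G_\delta$ in $\mathcal S_q$. The infimum of their entropies is $\frac12\log\Lambda$.*

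Such examples require an arithmetic resonance between $N$ and $\lambda$. Every sequence $N_j\to\infty$ has a subsequence on which $\Lambda^{t_j}/N_j\to c$ for some integers $t_j$ and some $c>0$. We say that such a subsequence has *type* $c$.

**Theorem C.** *If $c>0$ and $c\notin\mathbb Q(\lambda)$, the semiclassical measures along sequences of type $c$ are exactly the invariant probability measures $\mu\ge\frac12\mathrm{Leb}$.*

In higher dimensions the resonance is typically impossible.

**Theorem D.** *Let $A\in\mathrm{Sp}(2d,\mathbb Z)$ be totally irreducible, with an eigenvalue $\lambda'$ such that $1\le|\lambda'|<\Lambda$. Then every semiclassical measure satisfies $\mu\ge\frac12\mathrm{Leb}$.*

**Corollary.** *The bound $h(\mu)\ge\frac12h_{\rm top}(A)$ holds for all semiclassical measures of all totally irreducible $A$.*

Indeed, if Theorem D applies, use that entropy is affine and $h(\mathrm{Leb})=h_{\rm top}(A)$. Otherwise all eigenvalues have modulus $\Lambda^{\pm1}$, and (2) is the required bound.

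For $d\ge2$, Theorem D applies whenever the characteristic polynomial is irreducible and has exactly one root of modulus $\Lambda$. This is the setting of the full support theorem in [DJ].

For $d\ge3$ it applies to asymptotically 100% of matrices. By the appendix of Anderson and Lemke Oliver to [Ki], that proportion is totally irreducible with Galois group $S_2\wr S_d$. If all roots had modulus $\Lambda^{\pm1}$, we could choose two roots $a$ and $b\notin\{a,\bar a\}$ of modulus $\Lambda$. The automorphism that exchanges only $a$ and $a^{-1}$ would then violate $a\bar a=b\bar b$.

We do not classify the limits along all resonant sequences, and we do not claim that $1/2$ is sharp in Theorem D.

### Method

Theorem B follows the scheme by which Arnaiz and Macià [AM] classified the semiclassical measures of harmonic oscillators. They average a seed vector over a period of the quantum evolution, obtaining exact eigenfunctions for each ergodic measure. A density argument then gives all the other permitted measures. For cat maps, averaging a Gaussian seed is the construction of [FND].

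The new ingredient is the choice of seed. Observables half a period apart generate, in the limit, the noncommutative torus with multiplier $\sigma$. We show that every state of this torus supplies seeds. The locality estimate (4) below is of the kind found by Benatti, Narnhofer and Sewell [BNS].

Theorems C and D combine the same limit algebra with the splitting argument of [FN] and classical arguments of Rajchman and Pisot.

## 2. States

In §§2–5 we have $d=1$, and constants may depend on $A$ and $q$. The matrix $B$ acts diagonally on $\mathbb R^4$. We write $v=v^u+v^s$ for the decomposition into its $\lambda$- and $\lambda^{-1}$-eigenspaces, and $|v|$ for the sup norm.

By the GNS construction, the states are exactly the functions $\phi(v)=\langle\Omega,W(v)\Omega\rangle$, where $\Omega$ is a unit vector and the $W(v)$ are unitaries satisfying
$$W(v)W(w)=\sigma(v,w)W(v+w).$$
In such a representation,
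$$\langle W(-v-w)\Omega,W(-w)\Omega\rangle=\overline{\sigma(v,w)}\,\phi(v).\tag{3}$$
One example is the regular representation $W_0(v)\delta_w=\sigma(v,w)\delta_{v+w}$ on $\ell^2(\mathbb Z^4)$.

The set of states is convex, and compact under pointwise convergence. It is preserved by composition with $B$ and with the flip $(m,n)\mapsto(n,m)$, since both preserve $\sigma$.

**Proof of Theorem B(2).** Compactness and convexity follow from the preceding remarks. For an invariant probability measure $\nu$, put $\phi(m,n)=\mathbf 1_{m=0}\,\hat\nu(n)$. Its kernel is block diagonal in $m$, with blocks
$$e(q\Lambda\omega(m,n))\;\hat\nu(n'-n)\;e(-q\Lambda\omega(m,n')).$$
These are positive semidefinite, so $\phi$ is a state with marginals $\mathrm{Leb}$ and $\nu$. Averaging it with its flip gives $\frac12(\mathrm{Leb}+\nu)\in\mathcal S_q$. ∎

**Lemma 1.** *There are $C,c_1>0$ such that, for $v,w\in\mathbb Z^4$,*
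$$|\sigma(v,w)-1|\le C|v^u||w^s|,\tag{4}$$
$$|v^u||v^s|\ge c_1\quad\text{if }v\ne0.\tag{5}$$

*Proof.* We have $\Lambda w=\operatorname{sgn}(\lambda)Bw+(\Lambda-\Lambda^{-1})w^s$ and $[v^s,w^s]=0$. Hence
$$q\Lambda[v,w]\equiv q(\Lambda-\Lambda^{-1})[v^u,w^s]\pmod 1,$$
which gives (4). For nonzero $m\in\mathbb Z^2$, the number $\omega(m,Bm)=(\lambda^{-1}-\lambda)\omega(m^u,m^s)$ is a nonzero integer. This gives (5). ∎

## 3. From states to eigenfunctions

Let $k$ be admissible and $N=N_k\asymp\Lambda^k$. Checking on the two eigenspaces gives
$$B^k=u_{k+1}I-u_kB^{-1},\qquad B^{2k}=I+u_kB^k(B-B^{-1}).$$
Thus $B^k\equiv u_{k+1}I$ and $B^{2k}\equiv I$ modulo $2N$. In particular, $U_N^{2k}$ commutes with every $T_N(m)$ and is therefore scalar. Also
$$\frac{u_{k+1}}{2N}=q\Lambda+O(N^{-2}).\tag{6}$$

Put $W_k(m,n)=T_N(m+B^kn)$. By (1), $W_k(v)W_k(v')=\sigma_k(v,v')W_k(v+v')$, where
$$\sigma_k(v,v')=e\Big(\frac{\omega(m,m')+\omega(n,n')+u_{k+1}[v,v']}{2N}\Big)=\sigma(v,v')+O\Big(\frac{|v||v'|}{N}\Big).\tag{7}$$

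**Necessity in Theorem B(1).** Suppose that eigenvectors $\psi_k$ have semiclassical measure $\mu$. By (7), any subsequential pointwise limit of $v\mapsto\langle\psi_k,W_k(v)\psi_k\rangle$ is a state. Since $W_k(0,m)=U_N^{-k}T_N(m)U_N^k$, both of its marginals equal $\mu$. ∎

For the converse, we first transfer a state to $\mathcal H_N$.

**Lemma 2.** *For every state $\phi$ and every large admissible $k$, there is a positive linear functional $\rho_k$ on $\operatorname{End}\mathcal H_N$ with $\rho_k(I)=1$ and*
$$|\rho_k(W_k(v))-\phi(v)|\le C|v|N^{-1/2}\qquad(v\in\mathbb Z^4).$$

*Proof.* We claim that, for a small constant $c_0>0$,
$$\operatorname{tr}W_k(v)=0\qquad\text{when }0<|v|\le3c_0\sqrt N.$$
A nonzero trace requires $m+u_{k+1}n\equiv0\pmod N$. In this range that forces $n_i\ne0$ for some $i$. By (6), it also gives $\operatorname{dist}(2q\Lambda n_i,\mathbb Z)\le C|v|/N$. Since $2q\Lambda$ is a quadratic irrational, this distance is at least $c/|v|$. These bounds are incompatible when $c_0$ is small, which proves the claim.

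Let $Q=\{w\in\mathbb Z^4:|w|\le c_0\sqrt N\}$, and give $\operatorname{End}\mathcal H_N$ the inner product $N^{-1}\operatorname{tr}(S^*S')$. With $(W,\Omega)$ representing $\phi$, set
$$\Xi=|Q|^{-1/2}\sum_{w\in Q}W_k(w)\otimes W(-w)\Omega,\qquad \rho_k(S)=\langle\Xi,(S\otimes I)\Xi\rangle,$$
where $S$ acts by left multiplication. By the claim, $\Xi$ is a unit vector. For $v\in Q$, the claim and (3) give
$$\rho_k(W_k(v))=\frac{\phi(v)}{|Q|}\sum_{w\in Q\cap(Q-v)}\sigma_k(v,w)\overline{\sigma(v,w)}.$$
Now use (7) and $|Q\cap(Q-v)|/|Q|\ge1-C|v|N^{-1/2}$. For $v\notin Q$ the estimate is trivial. ∎

The next proposition is the averaging step. Lemma 2 reaches frequencies of size $\sqrt N\asymp\Lambda^{k/2}$. It therefore controls the times within $k/2$ of either $0$ or $k$, and these times make up a whole period.

**Proposition 3.** *Every ergodic $\mu\in\mathcal S_q$ is a semiclassical measure along the whole sequence $(N_k)$.*

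*Proof.* Take a state $\phi$ with both marginals $\mu$, and let $\rho_k$ be given by Lemma 2. Define the seminorm $\|S\|_k=\rho_k(S^*S)^{1/2}$. The operator
$$M_k(m)=\frac1{2k}\sum_{t\bmod 2k}U_N^{-t}T_N(m)U_N^t$$
commutes with $U_N$. With $I_k=[-k/2,k/2)\cap\mathbb Z$, it equals $\frac12(M'+M'')$, where
$$M'=\frac1k\sum_{t\in I_k}W_k(B^tm,0),\qquad M''=\frac1k\sum_{t\in I_k}W_k(0,B^tm).$$

Fix $m$. Then $\sum_{t\in I_k}|B^tm|=O_m(\sqrt N)$. If $v,v'$ are two of the frequencies in $M'$, or two of those in $M''$, then $\sigma(v,v')=1$. Lemma 2 and (7) give
$$\rho_k\big(W_k(v)^*W_k(v')\big)=\phi(v'-v)+O_m\big((|v|+|v'|)N^{-1/2}\big).$$
Expanding the squares, both $\|M'-\hat\mu(m)\|_k^2$ and $\|M''-\hat\mu(m)\|_k^2$ equal
$$\Big\|\frac1k\sum_{t\in I_k}e_m\circ A^t-\hat\mu(m)\Big\|_{L^2(\mu)}^2+O_m(1/k).$$
This tends to zero by the mean ergodic theorem. Hence $\|M_k(m)-\hat\mu(m)\|_k\to0$.

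The nonnegative operator
$$H_k=\sum_{m\in\mathbb Z^2}2^{-|m|}\big(M_k(m)-\hat\mu(m)\big)^*\big(M_k(m)-\hat\mu(m)\big)$$
commutes with $U_N$, and $\rho_k(H_k)\to0$ by dominated convergence. Since $\rho_k$ is a convex combination of vector functionals, some unit vector $g$ satisfies $\langle g,H_kg\rangle\le\rho_k(H_k)$.

For each eigenvalue $z$ of $U_N$, average this seed over the period:
$$g_z=\frac1{2k}\sum_{t=0}^{2k-1}z^{-t}U_N^tg.$$
These vectors are the components of $g$ in the eigenspaces of $U_N$. Since $H_k$ preserves those eigenspaces, some nonzero $g_z$ satisfies $\langle g_z,H_kg_z\rangle\le\rho_k(H_k)\|g_z\|^2$. For $\psi_k=g_z/\|g_z\|$ we obtain
$$\langle\psi_k,T_N(m)\psi_k\rangle=\langle\psi_k,M_k(m)\psi_k\rangle\longrightarrow\hat\mu(m)$$
for every $m$. ∎

## 4. Density of ergodic measures

**Proposition 4.** *The ergodic measures in $\mathcal S_q$ are dense in $\mathcal S_q$.*

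The proof adapts the standard approximation of a spin-chain state by a product over long blocks.

*Proof.* Let $\mu\in\mathcal S_q$, and let $\phi$ be a state with both marginals $\mu$, represented by $(W,\Omega)$. For a large even integer $L$, put
$$\Gamma=B^L,\qquad R=c_2\Lambda^{L/2},\qquad Q=\{w\in\mathbb Z^4:|w|\le R\}.$$
The constant $c_2$ is chosen below.

**Step 1: digit expansions.** For any finitely supported sequence $v_j\in\mathbb Z^4$ with $|v_j|\le4R$, and any $i\in\mathbb Z$,
$$\Big|\Big(\sum_{j<i}\Gamma^jv_j\Big)^u\Big|\le C_1R\Lambda^{(i-1)L},\qquad \Big|\Big(\sum_{j\ge i}\Gamma^jv_j\Big)^s\Big|\le C_1R\Lambda^{-iL}.\tag{8}$$
Choose $c_2$ so that $4C_1^2c_2^2<c_1$. If $\sum_j\Gamma^jv_j=0$, then (5) and (8) show that every partial sum $\sum_{j<i}\Gamma^jv_j$ vanishes. Thus
$$\sum_j\Gamma^jv_j=0,\quad |v_j|\le4R\quad\Longrightarrow\quad\text{all }v_j=0.\tag{9}$$

An *expansion* of $v$ is a finite sum $v=\sum_{j\in\mathbb Z}\Gamma^jv_j$ with digits $v_j\in\mathbb Z^4$, $|v_j|\le2R$. By (9), it is unique if it exists.

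We also need a splitting property. Fix $v,v'$. If $p$ is sufficiently large and $v+\Gamma^pv'$ has an expansion, then so do $v$ and $v'$. To see this, let $v_j$ be the digits of $v+\Gamma^pv'$, put $i=\lfloor p/2\rfloor$, and consider
$$r=v-\sum_{j<i}\Gamma^jv_j=\sum_{j\ge i}\Gamma^jv_j-\Gamma^pv'.$$
For large $p$, the numbers $|r^u|$ and $|r^s|$ are at most twice the respective bounds in (8). So $r=0$ by (5), which gives both expansions.

**Step 2: a block state.** For $\mathbf w=(w_j)_{|j|\le K}$, put
$$\xi(\mathbf w)=W_0(\Gamma^Kw_K)\cdots W_0(\Gamma^{-K}w_{-K})\delta_0.$$
This is a unimodular multiple of $\delta_{\sum\Gamma^jw_j}$. By (9),
$$\Xi_K=|Q|^{-(2K+1)/2}\sum_{\mathbf w\in Q^{2K+1}}\xi(\mathbf w)\otimes\bigotimes_{|j|\le K}W(-w_j)\Omega$$
is a unit vector. Let $\Phi$ be a subsequential limit, as $K\to\infty$, of the states $v\mapsto\langle\Xi_K,(W_0(v)\otimes I)\Xi_K\rangle$. Then $\Phi(v)=0$ unless $v$ has an expansion.

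Suppose that $v=(m,0)$ has an expansion. By (9), its digits have the form $v_j=(m_j,0)$. Hence $W_0(v)$ is the product of the commuting operators $W_0(\Gamma^jv_j)$. For large $K$, move each of them to its place in $\xi(\mathbf w)$, using $W_0(a)W_0(b)=\sigma(a,b)^2W_0(b)W_0(a)$. This gives
$$W_0(v)\xi(\mathbf w)=\Big(\prod_j\sigma(v_j,w_j)\,\sigma(r_j,w_j)^2\Big)\,\xi\big((w_j+v_j)_j\big),\qquad r_j=\sum_{i<j}\Gamma^{i-j}v_i.$$
By (3) and (9), it follows that
$$\Phi(m,0)=\prod_{j\in\mathbb Z}\hat\mu(m_j)\gamma_j(m),\qquad \gamma_j(m)=\frac1{|Q|}\sum_{w\in Q\cap(Q-v_j)}\sigma(r_j,w)^2.\tag{10}$$
All factors have modulus at most one. The product converges, since (4) gives
$$|\sigma(\Gamma^{i-j}v_i,w)^2-1|\le CR|v_i|\Lambda^{-(j-i)L}\qquad(i<j,\ w\in Q).\tag{11}$$

The flip preserves $Q$ and $\sigma$ and commutes with $\Gamma$. The same calculation therefore gives $\Phi(0,m)=\Phi(m,0)$. Call the common marginal $\mu_L$. By (10), it is $A^L$-invariant.

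**Step 3: $\mu_L$ is mixing for $A^L$.** We must show that
$$\hat\mu_L(m+\Gamma^pm')\to\hat\mu_L(m)\hat\mu_L(m')\qquad(p\to\infty).$$
If $(m,0)$ or $(m',0)$ has no expansion, both sides vanish for large $p$, by Step 1.

Otherwise, for large $p$, the digits of $m+\Gamma^pm'$ are those of $m$ together with those of $m'$ shifted by $p$. For $j<p/2$ we have $\gamma_j(m+\Gamma^pm')=\gamma_j(m)$. For $j\ge p/2$, (11) gives
$$\gamma_j(m+\Gamma^pm')=\gamma_{j-p}(m')+O_{m,L}(\Lambda^{-jL}).$$
The required convergence now follows from (10).

**Step 4: approximation.** If $|m|\le R$, the expansion of $(m,0)$ consists of the single digit $v_0=(m,0)$. Then $\gamma_j=1$ for $j<0$, and $\gamma_0=1+O(|m|/R)$. By (11),
$$\sum_{j>0}|\gamma_j-1|\le CR|m|\Lambda^{-L}\le C|m|/R.$$
Hence $|\hat\mu_L(m)-\hat\mu(m)|\le C|m|/R$. This bound is trivial for $|m|>R$, so it holds for all $m$.

The measure
$$\bar\mu_L=\frac1L\sum_{-L/2\le t<L/2}A^t_*\mu_L$$
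is $A$-invariant. It is ergodic, because it agrees with $\mu_L$ on $A$-invariant sets. It lies in $\mathcal S_q$, as one sees by averaging the states $\Phi\circ B^t$. Finally, invariance of $\mu$ gives
$$|\widehat{\bar\mu_L}(m)-\hat\mu(m)|\le\frac{C}{LR}\sum_{|t|\le L/2}|B^tm|\le\frac{C|m|}{L}.$$
Thus $\bar\mu_L\to\mu$. ∎

**End of the proof of Theorem B.** By a diagonal argument, the set of semiclassical measures along the whole sequence $(N_k)$ is closed. Propositions 3 and 4 therefore complete part (1).

For part (3), the ergodic measures form a $G_\delta$ among the invariant measures. By Proposition 4, they form a dense $G_\delta$ in $\mathcal S_q$. This remains true after removing $\mathrm{Leb}$, which is not an isolated point of $\mathcal S_q$. The remaining ergodic measures are singular, and so they have no atoms by [FN, Theorem 1.1].

Entropy is upper semicontinuous because $A$ is expansive. Approximating $\frac12(\mathrm{Leb}+\delta_0)$ thus gives such measures with entropy less than $\frac12\log\Lambda+\varepsilon$, for any $\varepsilon>0$. The matching lower bound is (2). ∎

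## 5. Gibbs measures: proof of Theorem A

Fix $q=1$. We show that $\mu_f\in\mathcal S_1$. The main point is that the Weyl quantization of a Gibbs density on $\mathbb T^4$ is a positive operator.

For a function $G=\sum_vG_ve_v$ on $\mathbb T^4$, define
$$\|G\|_0=\sum_v|G_v|,\qquad \|G\|=\sum_v|G_v|\big(1+|v^s|^{1/4}\big).$$
Both norms are submultiplicative for the pointwise product. The norm $\|\cdot\|_0$ is also submultiplicative for the associative product
$$e_v\star e_w=\sigma(v,w)e_{v+w}.$$
The map $\alpha e_v=e_{Bv}$ is an automorphism of both products and preserves $\|\cdot\|_0$.

Put
$$F(x,y)=f(x)+f(y),\qquad \eta=\sum_w|F_w|(1+|w|)^{3/4},\qquad P_\ell=\exp\Big(\sum_{t=0}^{\ell-1}\alpha^tF\Big).$$
All exponentials are pointwise. Cauchy–Schwarz on $\mathbb Z^2$ gives $\eta\le C\|f\|_{H^2}\le C\|f\|_{C^2}$. Also $\|F\|\le C\eta$.

**Lemma 5.** *There is $\eta_0>0$ such that, if $\eta\le\eta_0$, every $P_\ell$ is invertible in the Banach algebra defined by $\star$ and $\|\cdot\|_0$.*

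*Proof.* **Step 1: comparing the two products.** Let
$$E_\ell=\alpha^{-\ell}P_\ell=\exp\Big(\sum_{t=1}^\ell\alpha^{-t}F\Big).$$
The map $\tau_ve_w=\sigma(w,v)e_w$ is composition with a translation of $\mathbb T^4$, and $G\star e_v=(\tau_vG)e_v$. Hence
$$E_\ell\star e_v=E_\ell\exp(D_{\ell,v})\,e_v,\qquad D_{\ell,v}=\sum_{t=1}^\ell(\tau_v-1)\alpha^{-t}F.$$
If $|v^s|\le1$, then (4) gives
$$|\sigma(B^{-t}w,v)-1|\le\min(2,C\Lambda^{-t}|w|)\le C\Lambda^{-t/2}|w|^{1/2}.$$
Also $\|e_{B^{-t}w}\|\le C\Lambda^{t/4}(1+|w|)^{1/4}$. Summing over $t$ and $w$, we obtain, uniformly in $\ell$,
$$\|D_{\ell,v}\|\le C\eta\qquad(|v^s|\le1).\tag{12}$$

**Step 2: a contraction.** Split $G=G^\flat+G^\sharp$, where $G^\flat$ contains the frequencies with $|v^s|\le1$. By Step 1,
$$E_\ell G=E_\ell\star G^\flat+E_\ell\,\mathcal R_\ell G,\qquad \mathcal R_\ell G=G^\sharp+\sum_{|v^s|\le1}G_v\big(1-\exp D_{\ell,v}\big)e_v.$$
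Put $\mathcal L_\ell G=\exp(F)\,\alpha\mathcal R_\ell G$. Apply $\alpha^\ell$ to the last identity and use $P_\ell=P_{\ell-1}\,\alpha^{\ell-1}(\exp F)$. For $\ell\ge1$ this gives
$$P_\ell\,\alpha^\ell G=P_\ell\star\alpha^\ell G^\flat+P_{\ell-1}\,\alpha^{\ell-1}(\mathcal L_\ell G).\tag{13}$$

Since $B$ contracts $v^s$ by the factor $\Lambda^{-1}$,
$$\|\alpha G\|\le\|G\|,\qquad \|\alpha G^\sharp\|\le\beta_0\|G^\sharp\|,\qquad \beta_0=\tfrac12(1+\Lambda^{-1/4})<1.$$
Fix $\beta\in(\beta_0,1)$. For small $\eta$, (12) yields
$$\|\mathcal L_\ell G\|\le \exp(C\eta)(\beta_0+C\eta)\|G\|\le\beta\|G\|.$$

Now $P_{\ell+1}-P_\ell=P_\ell\,\alpha^\ell(\exp F-1)$. Apply (13) repeatedly, starting with $G=\exp F-1$ and stopping at $P_0=1$. We obtain
$$P_{\ell+1}=P_\ell+\sum_{j=0}^\ell P_{\ell-j}\star g_{\ell,j},\qquad\|g_{\ell,j}\|_0\le C\eta\beta^j.\tag{14}$$

**Step 3: induction.** Put $\delta=1-\sqrt\beta$. We show that $P_{\ell+1}=P_\ell\star(1+b_\ell)$ for some $b_\ell$ with $\|b_\ell\|_0\le\delta$.

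Suppose this holds for all smaller indices. Then, with inverses taken for $\star$,
$$P_{\ell-j}=P_\ell\star(1+b_{\ell-1})^{-1}\star\cdots\star(1+b_{\ell-j})^{-1}.$$
The product of these $j$ inverses has norm at most $(1-\delta)^{-j}=\beta^{-j/2}$. Substitution in (14) gives the required factorization, with
$$\|b_\ell\|_0\le C\eta\sum_{j\ge0}\beta^{j/2}=C\eta/\delta\le\delta$$
when $\eta$ is small. Thus $P_\ell$ is a product of invertible elements. ∎

**Proof of Theorem A.** The map $\pi(G)=\sum_vG_vW_0(v)$ is a bounded homomorphism for $\star$, and it sends real functions to self-adjoint operators. By Lemma 5, $\pi(P_\ell)$ is self-adjoint and invertible.

The same holds with $f$ replaced by $rf$, for $0\le r\le1$. This gives a norm-continuous path of invertible self-adjoint operators from $I$ to $\pi(P_\ell)$. Hence $\pi(P_\ell)$ is positive.

Its matrix entries are
$$\langle\delta_{-w},\pi(P_\ell)\delta_{-v}\rangle=\overline{\sigma(v,w)}\int_{\mathbb T^4}P_\ell\,e_{w-v}.$$
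Therefore $\phi_\ell(v)=\int P_\ell e_v\big/\int P_\ell$ is a state. Both marginals of $\phi_{2\ell}\circ B^\ell$ are proportional to $\exp\big(\sum_{t=-\ell}^{\ell-1}f\circ A^t\big)\,dx$. A subsequential limit of these states has both marginals equal to $\mu_f$. So $\mu_f\in\mathcal S_1$, and Theorem B(1) applies. ∎

## 6. The Lebesgue component: proofs of Theorems C and D

Now let $d\ge1$ and let $A$ be totally irreducible. This includes every hyperbolic matrix when $d=1$. The eigenvalues $\lambda_1,\dots,\lambda_{2d}$ are distinct Galois conjugates, and none is a root of unity. So $\mathrm{Leb}$ is ergodic, and $\Lambda>1$ by Kronecker's theorem.

Let eigenvectors $\psi_j$ have semiclassical measure $\mu$ along $N_j$. Choose integers $t_j$ with $\Lambda^{t_j}\asymp N_j$. After passing to a subsequence,
$$B^{t_j}/N_j\longrightarrow Z\ne0.$$
The real matrix $Z$ commutes with $B$. Its range lies in the sum of the eigenspaces with eigenvalues of modulus $\Lambda$.

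**Proposition 6.** *If $\mu\not\ge\frac12\mathrm{Leb}$, there are nonzero $m,n\in\mathbb Z^{2d}$ such that*
$$y(t)=\omega(m,B^tZn)$$
*tends to zero modulo $1$ along an infinite subset of $\mathbb N$ with bounded gaps.*

*Proof.* **Step 1: limit operators.** Pass to a subsequence on which $\langle\psi_j,T_{N_j}(m+B^{t_j}n)\psi_j\rangle$ converges for all $m,n$. By (1), the multipliers of these operators converge to
$$e\big(\tfrac12\omega(m,Zn')+\tfrac12\omega(Zn,m')\big).$$
Apply the GNS construction and restrict to $n=0$ and to $m=0$. We obtain unitary representations $X,Y$ of $\mathbb Z^{2d}$ and a unit vector $\Omega$ such that
$$X(m)Y(n)=e(m\cdot h_n)\,Y(n)X(m),\qquad h_n=JZn,\tag{15}$$
$$\langle\Omega,X(m)\Omega\rangle=\langle\Omega,Y(m)\Omega\rangle=\hat\mu(m).$$
The identity for $Y$ uses that the $\psi_j$ are eigenvectors. By (15), conjugation by $Y(n)$ translates the projection-valued measure of $X$ on $\mathbb T^{2d}$ by $h_n$.

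**Step 2: the singular part overlaps a translate of itself.** By ergodicity of $\mathrm{Leb}$, we can write $\mu=a\,\mathrm{Leb}+\nu$ with $\nu$ invariant and singular. Our hypothesis says that $a<\frac12$.

Choose a Lebesgue-null Borel set $\Sigma$ carrying $\nu$. Enlarge it to be invariant under the countable group of translations $\{h_n\}$. The spectral projection $\Pi$ of $X$ on $\Sigma$ then commutes with $Y$. The vector $\Omega'=\Pi\Omega$ has $X$-spectral measure $\nu$, and $Y(n)\Omega'$ has as $X$-spectral measure the translate of $\nu$ by $h_n$.

Suppose these two measures were mutually singular for every $n\ne0$. Then $\langle\Omega',Y(n)\Omega'\rangle=0$ for all $n\neq0$, so the $Y$-spectral measure of $\Omega'$ would be $(1-a)\mathrm{Leb}$. Since $\Pi$ commutes with $Y$, this measure is dominated by the $Y$-spectral measure of $\Omega$, which is $\mu$. That would give $a\ge1-a$, a contradiction.

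Hence there are $n\ne0$ and a nonzero positive measure $\nu_1\le\nu$ whose translate $\nu_2$ by $h_n$ also satisfies $\nu_2\le\nu$.

**Step 3: reversing time.** For $m\in\mathbb Z^{2d}$ and $i=1,2$, put $g_i=d\nu_i/d\nu$ and
$$a_i(t)=\hat\nu_i(B^{-t}m)=\int e_m\,(g_i\circ A^t)\,d\nu.$$
Then
$$a_2(t)-a_1(t)=\big(e(y(t))-1\big)a_1(t).\tag{16}$$
As $t\to-\infty$, we have $y(t)\to0$, so (16) tends to zero. By the spectral theorem on $L^2(\nu)$, the left side of (16) is the sequence of Fourier coefficients of a finite complex measure $\kappa$ on the circle.

Rajchman's theorem says that if such a sequence tends to zero in one direction, it does so in both. (The measures whose coefficients vanish at $-\infty$ form a norm-closed space stable under multiplication by trigonometric polynomials. Together with $\kappa$, that space therefore contains $\bar\kappa\ll|\kappa|$.) Thus (16) also tends to zero as $t\to+\infty$.

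**Step 4: choosing $m$.** Let $\bar g$ be the orthogonal projection of $g_1$ onto the invariant functions in $L^2(\nu)$. The measure $\bar g\nu$ is nonzero and singular. So there is $m\ne0$ with $b=\int e_m\bar g\,d\nu\ne0$.

By the mean ergodic theorem, the average of $a_1(t)$ over an interval of length $\ell$ tends to $b$ as $\ell\to\infty$, uniformly in the position of the interval. Hence the set $\{t\in\mathbb N:|a_1(t)|\ge|b|/2\}$ is infinite and has bounded gaps. By Step 3, $e(y(t))\to1$ along this set. ∎

The last ingredient is a variant of Pisot's theorem.

**Lemma 7.** *Suppose that $y(t)=\sum_i\xi_i\lambda_i^t$ is real and tends to zero modulo $1$ along an infinite set $\mathcal T\subset\mathbb N$ with bounded gaps. Then there is $p\in\mathbb Q[x]$ such that $\xi_i=p(\lambda_i)$ whenever $|\lambda_i|\ge1$.*

*Proof.* Colour each positive integer by its distance to the next element of $\mathcal T$. By van der Waerden's theorem, there is $\ell$ such that every interval $[t,t+\ell]$, $t\geq1$, contains a progression
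$$\{t+a+jb:\ 0\le j<2d\}\subset\mathcal T,\qquad b\ge1.$$
By total irreducibility, the numbers $\lambda_1^{a+jb}$ form a $\mathbb Q$-basis of $\mathbb Q(\lambda_1)$. So there is a relation
$$M=\sum_jk_j\lambda_1^{a+jb}$$
with integers $M\ge1$ and $k_j$. Only finitely many pairs $(a,b)$ occur, so we may take $M$ fixed and the $k_j$ bounded.

The same relation holds for every conjugate $\lambda_i$. Therefore $My(t)=\sum_jk_j\,y(t+a+jb)$, and this tends to zero modulo $1$ as $t\to\infty$ through *all* integers.

The nearest integers to $My(t)$ then eventually satisfy the integer recurrence given by the characteristic polynomial of $A$. By a dimension count, every rational solution of this recurrence has the form $M\sum_ip(\lambda_i)\lambda_i^t$ with $p\in\mathbb Q[x]$. Thus
$$\sum_i\big(\xi_i-p(\lambda_i)\big)\lambda_i^t\longrightarrow0.$$
Apply an inverse Vandermonde matrix to $2d$ consecutive values. Each summand must tend to zero, which proves the lemma. ∎

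**Proof of Theorem D.** Suppose $\mu\not\ge\frac12\mathrm{Leb}$, and take $m,n,y$ from Proposition 6. Then $y(t)=\sum_i\xi_i\lambda_i^t$, with $\xi_i=0$ unless $|\lambda_i|=\Lambda$.

Since $1\le|\lambda'|<\Lambda$, the polynomial of Lemma 7 vanishes at $\lambda'$. It therefore vanishes at every eigenvalue, and $y\equiv0$. Consequently
$$\omega(B^am,ZB^bn)=y(b-a)=0\qquad(a,b\in\mathbb Z).$$
By irreducibility, the orbits of $m$ and of $n$ each span $\mathbb R^{2d}$. So $Z=0$, a contradiction. ∎

**Proof of Theorem C.** Let $d=1$, and let $\mu$ be a semiclassical measure along a sequence of type $c$. After passing to a subsequence, $Zn=\pm c\,n^u$. If $\mu\not\ge\frac12\mathrm{Leb}$, Proposition 6 and Lemma 7 give
$$c\,\omega(m,n^u)\in\mathbb Q(\lambda)$$
for some nonzero $m,n\in\mathbb Z^2$. The number $\omega(m,n^u)$ lies in $\mathbb Q(\lambda)$, and it is nonzero because both eigenlines are irrational. Hence $c\in\mathbb Q(\lambda)$. This proves one inclusion.

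Conversely, let $\mu\ge\frac12\mathrm{Leb}$ be an invariant probability measure. By Theorem B, for every $q$ it is a semiclassical measure along $N_k=|u_k|/(2q)$. For each $i\in\mathbb Z$,
$$\Lambda^{k-i}/N_k\longrightarrow2q(\Lambda-\Lambda^{-1})\Lambda^{-i}.$$
As $q$ and $i$ vary, these limits are dense in $(0,\infty)$. A diagonal argument realizes $\mu$ along a sequence of any prescribed type $c>0$. ∎
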